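\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\e}{\mathrm{e}}
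\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ad}{a^\dagger}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\ns}{ns}
\DeclareMathOperator{\ds}{ds}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\nd}{nd}

\title{Area law and Goldstone logarithm for the entanglement entropy of the dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spatial entanglement in the ground state of $N$ repulsive bosons on a three-dimensional torus in the Gross--Pitaevskii regime. For every region of finite perimeter, we determine the von Neumann entropy up to an error that vanishes as $N\to\infty$. For a slab, and in the subsequent limit where the torus is large compared to the healing length, we prove the formula predicted by Metlitski and Grover for phases with a broken continuous symmetry: the entropy is the sum of an area term, of $\frac12\ln(\rho_sL^2/c)$, and of a constant that depends only on the geometry. The entropy per unit area is $\frac{4\ln2-1}{6}$ times the product of density and scattering length.
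\end{abstract}

\section{Introduction}

Let $\Psi\in L^2(\Lambda^N)$ be a normalized symmetric wave function of $N$ particles on the torus $\Lambda=\T^3$, $\T=\R/\Z$. If $\Lambda$ is divided into a region $A$ and its complement $B$, the bosonic Fock space factorizes,
\begin{equation}
\cF(L^2(\Lambda))=\cF(L^2(A))\otimes\cF(L^2(B))\,.
\end{equation}
Measurements inside $A$ are described by the partial trace $\omega_A$ of $|\Psi\rangle\langle\Psi|$ over the second factor. The entanglement between the two regions is quantified by the entropy
\begin{equation}
S(\omega_A)=-\Tr\,\omega_A\ln\omega_A\,.
\end{equation}

For ground states of local Hamiltonians, this entropy is usually expected to grow like the area of $\partial A$. Metlitski and Grover \cite{MG} predicted that a spontaneously broken continuous symmetry is visible in the corrections to this law. For a three-dimensional superfluid on a torus of side $L$, and a region with flat boundary, their formula is
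\begin{equation}\label{eq:MG}
S(\omega_A)=C\,|\partial A|+\frac12\ln\frac{\rho_sL^2}{c}+\gamma+o(1)\,.
\end{equation}
Here, $\rho_s$ is the stiffness of the phase and $c$ is the speed of sound. The coefficient $C$ depends on the model, whereas $\gamma$ should depend only on the geometry. The argument in \cite{MG} replaces the many-body system by a nonlinear sigma model, which is then expanded formally.

In this article, we derive \eqref{eq:MG} from the $N$-body Schr\"odinger operator of a dilute gas, and we compute $C$. We work in the Gross--Pitaevskii regime, where the Hamiltonian is
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N(-\Delta_j)+\sum_{1\le i<j\le N}N^2V\big(N(x_i-x_j)\big)\,.
\end{equation}
Its ground state $\Psi_N$ is unique up to a phase, and we write $S_N(A)$ for the entanglement entropy of $\Psi_N$.

\subsection{Assumptions}

\begin{assumption}\label{ass:V}
The potential $V\in L^3(\R^3)$ is non-negative, radial, compactly supported and not zero.
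\end{assumption}

\begin{assumption}\label{ass:A}
The set $A\subset\Lambda$ has measure $\theta\in(0,1)$ and finite perimeter, i.e., $|A\triangle(A+h)|\le C|h|$ for all $h\in\R^3$.
\end{assumption}

We denote the scattering length of $V$ by $\fa$ and put
\begin{equation}
\lambda:=\sqrt{16\pi\fa}\,.
\end{equation}
After multiplying lengths by $L$, \eqref{eq:HN} describes a gas of density $\rho=N/L^3$ and scattering length $a_s=\fa L/N$. In our units $\hbar=2m=1$, the speed of sound and the stiffness of this gas are $c=\sqrt{16\pi\rho a_s}$ and $\rho_s=2\rho$. Hence
\begin{equation}\label{eq:units}
\lambda^2=16\pi\rho a_sL^2\,,\qquad \frac{\rho_sL^2}{c}=\frac{2N}{\lambda}\,.
\end{equation}
Thus $\lambda$ is the side of the box in units of the healing length $(16\pi\rho a_s)^{-1/2}$, and $N\to\infty$ at fixed $\lambda$ is the dilute limit $\rho a_s^3\to0$.

\subsection{Main results}

Our main result concerns the slab $A_\ell=(-\ell/2,\ell/2)\times\T^2$.

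\begin{theorem}\label{thm:MG}
For each $\ell\in(0,1)$, there are a number $\gamma(\ell)$ and a function $\varepsilon_\ell$ with $\varepsilon_\ell(\lambda)\to0$ as $\lambda\to\infty$ such that, for every $V$ satisfying Assumption~\ref{ass:V},
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\Big(S_N(A_\ell)-\frac{4\ln2-1}{48\pi}\,\lambda^2-\frac12\ln\frac{2N}{\lambda}\Big)=\gamma(\ell)+\varepsilon_\ell(\lambda)\,.
\end{equation}
\end{theorem}

By \eqref{eq:units} and $|\partial A|=2L^2$, this is \eqref{eq:MG} with
\begin{equation}\label{eq:coefficient}
C=\frac{4\ln 2-1}{6}\,\rho\,a_s\approx0.2954\,\rho\,a_s\,.
\end{equation}

The limit $N\to\infty$ can be computed for general regions. To state the result, let $W$ be a positive operator, bounded with bounded inverse, and let $W_{ij}$ be its blocks with respect to two orthogonal closed subspaces $\fk_1,\fk_2$. If $W_{12}$ is compact, we denote by $\sigma_j\in[0,1)$ the singular values of
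\begin{equation}\label{eq:Sigma}
\Sigma:=W_{11}^{-1/2}W_{12}W_{22}^{-1/2}\,.
\end{equation}
We put $\nu_j:=(1-\sigma_j^2)^{-1/2}$ and
\begin{equation}\label{eq:cE}
\cE(W;\fk_1,\fk_2):=\sum_jh(\nu_j)\,,\qquad h(\nu):=\tfrac{\nu+1}2\ln\tfrac{\nu+1}2-\tfrac{\nu-1}2\ln\tfrac{\nu-1}2\,.
\end{equation}
Let $\fh_\perp$, $\fh_A$ and $\fh_B$ be the spaces of functions with integral zero in $L^2(\Lambda)$, $L^2(A)$ and $L^2(B)$. Let $W_\lambda$ be the Fourier multiplier $\sqrt{1+\lambda^2/p^2}$ on $\fh_\perp$, and define
\begin{equation}
v_A:=\lr{1_A-\theta,W_\lambda^{-1}(1_A-\theta)}\,,\qquad \cE_A:=\cE(W_\lambda;\fh_A,\fh_B)\,.
\end{equation}
Since $N$ is fixed, $\omega_A=\bigoplus_n\omega_{A,n}$ is block diagonal in the number $n$ of particles in $A$.

\begin{theorem}\label{thm:general}
Let Assumptions \ref{ass:V} and \ref{ass:A} hold.
\begin{enumerate}
\item[(a)] The quantity $\cE_A$ is finite, and
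\begin{equation}\label{eq:general}
\lim_{N\to\infty}\Big(S_N(A)-\frac12\ln(2\pi\e Nv_A)\Big)=\cE_A\,.
\end{equation}
\item[(b)] There are isometries $\mathcal U_{N,n}$ from the $n$-particle sector of $\cF(L^2(A))$ into $\cF(\fh_A)$ and a state $\omega$ on $\cF(\fh_A)$ such that
\begin{equation}\label{eq:tower}
\lim_{N\to\infty}\sum_{n=0}^N\Tr\bigg|\,\mathcal U_{N,n}\,\omega_{A,n}\,\mathcal U_{N,n}^*-\frac{\e^{-(n-\theta N)^2/(2Nv_A)}}{\sqrt{2\pi Nv_A}}\;\omega\,\bigg|=0\,.
\end{equation}
The state $\omega$ is unitarily equivalent to $Z^{-1}\exp(-\sum_j\epsilon_j\ad_ja_j)$, where $\epsilon_j=\ln\frac{\nu_j+1}{\nu_j-1}\in(0,\infty]$ and the $\nu_j$ are those in the definition of $\cE_A$.
\end{enumerate}
\end{theorem}

\begin{remark}
The order of limits in Theorem~\ref{thm:MG} is $N\to\infty$ first and $\lambda\to\infty$ second. The unscaled potential $V_0$ can be kept fixed, by choosing $V=g^{-2}V_0(\cdot/g)$ and $L=N/g$. By a diagonal argument, \eqref{eq:MG} then also holds along sequences where $\rho\to0$ and $\lambda\to\infty$ slowly. Metlitski and Grover expect \eqref{eq:MG} also for $L\to\infty$ at fixed density, and we do not prove this. For that limit, proofs of condensation have only recently been announced \cite{OAbec}.
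\end{remark}

\begin{remark}
The constant $\gamma(\ell)$ is given by the exponentially convergent series \eqref{eq:gamma}, whose terms are defined through Fredholm determinants. We do not evaluate it in closed form.
\end{remark}

The entropy is not continuous in the norm of the wave function, and $S_N(A)$ diverges with $N$. Moreover, the condensate extends over both regions, so that removing it does not respect the tensor product. We therefore fix the number of particles in $A$ and remove one condensate on each side. In the limit, this number becomes one of the field variables of Bogoliubov theory, and the remaining state is the Bogoliubov vacuum conditioned on that variable. This leads to Theorem~\ref{thm:general}. For a slab, $\cE_A$ is a sum over transverse momenta. We compare each term with a half-line problem, which can be diagonalized by elliptic functions.

We know of no earlier proof of \eqref{eq:MG} for an interacting many-body Hamiltonian, and we have not found the value \eqref{eq:coefficient} in the literature. The logarithm was observed in spin-wave and Monte Carlo calculations for lattice magnets \cite{SLRL,KHMS,KHIM}, and an area law was observed in simulations of superfluid helium \cite{HRMD}. For the Bose gas, the entanglement entropy has been calculated for pure condensates \cite{Si,KRS,DY} and studied within the Bogoliubov approximation \cite{FR,SF}. Rigorous area bounds are available for harmonic lattices \cite{CEP,ECP} and under the assumption of a spectral gap, in one dimension \cite{Ha,KK} and recently in two \cite{OAarea}. These bounds do not identify subleading terms.

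Section~\ref{sec:framework} introduces the formalism and contains the information on $\Psi_N$ that we take from \cite{BBCS}. In Section~\ref{sec:picture}, we compare our results with the ideal gas and with the predicted entanglement spectrum. The theorems are proved in Section~\ref{sec:proofs}.

\section{Many-body framework}\label{sec:framework}

\subsection{Excitations from the condensate}

For a unit vector $\phi$ in a Hilbert space $\fk$, we have $\cF(\fk)=\cF(\C\phi)\otimes\cF(\{\phi\}^\perp)$. An $n$-particle vector is of the form $\sum_{k=0}^n|n-k\rangle_\phi\otimes\xi^{(k)}$, where $|j\rangle_\phi=\phi^{\otimes j}$ and $\xi^{(k)}$ has $k$ particles. The excitation map $U_{n,\phi}$ of \cite{LNSS} sends it isometrically to $\bigoplus_k\xi^{(k)}\in\cF(\{\phi\}^\perp)$.

We use this map for the three condensates $\varphi=1$, $\varphi_A=\theta^{-1/2}1_A$ and $\varphi_B=(1-\theta)^{-1/2}1_B$, in $L^2(\Lambda)$, $L^2(A)$ and $L^2(B)$, respectively. With
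\begin{equation}\label{eq:u}
u:=\frac{1_A-\theta}{\sqrt{\theta(1-\theta)}}=\sqrt{1-\theta}\,\varphi_A-\sqrt\theta\,\varphi_B\,,
\end{equation}
we have $\varphi_A=\sqrt\theta\,\varphi+\sqrt{1-\theta}\,u$ and $\fh_\perp=\C u\oplus\fh_A\oplus\fh_B$. For real $f$, define
\begin{equation}
\sx(f):=\tfrac1{\sqrt2}\big(a(f)+\ad(f)\big)\,,\qquad \spp(f):=\tfrac1{\ii\sqrt2}\big(a(f)-\ad(f)\big)\,.
\end{equation}
We identify $|j\rangle_u$ with the $j$-th Hermite function, so that $\sx(u)$ is multiplication by $x\in\R$ and
\begin{equation}\label{eq:ident}
\cF(\fh_\perp)=L^2(\R;\cG)\,,\qquad\cG:=\cF(\fh_A)\otimes\cF(\fh_B)\,.
\end{equation}
The number of particles in $\fh_\perp$ is denoted by $\cN$, the number of particles in $A$ by $N_A$, and the vacuum by $\Omega$.

\subsection{Quasi-free states}

Let $W\ge c>0$ be a real operator on $\fk$ such that $W-1$ is Hilbert--Schmidt. Up to a phase, there is a unique unit vector $\chi_W\in\cF(\fk)$ with
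\begin{equation}\label{eq:chiW}
\big(\sx(Wf)+\ii\spp(f)\big)\chi_W=0\qquad\text{for all real }f\in\fk\,.
\end{equation}
In finite dimension, this is the Gaussian proportional to $\e^{-\lr{y,Wy}/2}$. In general, it is the image of $\Omega$ under the Bogoliubov transformation for the substitution $y\mapsto W^{1/2}y$, which is unitarily implementable by Shale's theorem \cite{Sh}. Part (a) of the next lemma is the usual formula for Gaussian states (see \cite{ECP}). All subspaces in the lemma are invariant under complex conjugation.

\begin{lemma}\label{lem:QF}
\begin{enumerate}
\item[(a)] If $\fk=\fk_1\oplus\fk_2$, the reduced state of $\chi_W$ on $\cF(\fk_1)$ is unitarily equivalent to $Z^{-1}\exp(-\sum_j\epsilon_j\ad_ja_j)$ with $\epsilon_j=\ln\frac{\nu_j+1}{\nu_j-1}$. Its entropy is $\cE(W;\fk_1,\fk_2)$.
\item[(b)] Let $\fk=\C u\oplus\fk'$ for a real unit vector $u$, and let $W'$ be the compression of $W$ to $\fk'$. Then, for some real $w\in\fk'$,
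\begin{equation}\label{eq:conditional}
\chi_W(x)=f(x)^{1/2}\,\e^{\ii x\spp(w)}\chi_{W'}\,,
\end{equation}
where $f$ is the centred Gaussian density with variance $\frac12\lr{u,W^{-1}u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitutions $y_i\mapsto W_{ii}^{-1/2}y_i$ are implemented by unitaries on $\cF(\fk_i)$. They replace $W$ by $\left(\begin{smallmatrix}1&\Sigma\\ \Sigma^*&1\end{smallmatrix}\right)$. In a basis of singular vectors of $\Sigma$, the state is then a tensor product of vacua and of two-mode states proportional to $\exp(-\frac12(y_1^2+y_2^2)-\sigma_jy_1y_2)$. The marginal of such a state is quasi-free with $\lr{\spp^2}=\frac12$, $\lr{\sx^2}=\frac12\nu_j^2$ and $\lr{\sx\spp+\spp\sx}=0$. After a dilation, it is the thermal state with parameter $\epsilon_j$, whose entropy is $h(\nu_j)$. This proves (a).

For (b), let $W'w$ be the component of $Wu$ in $\fk'$. For $y\in\fk'$,
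\[
\lr{xu+y,W(xu+y)}=\frac{x^2}{\lr{u,W^{-1}u}}+\lr{y+xw,W'(y+xw)}\,.
\]
The unitary $\e^{\ii\sx(u)\spp(w)}$ implements the substitution $y\mapsto y+xw$. It therefore maps the solution of \eqref{eq:chiW} for $\lr{u,W^{-1}u}^{-1}\oplus W'$ to the solution for $W$.
\end{proof}

\subsection{The ground state of $H_N$}

Put $\chi_N:=U_{N,\varphi}\Psi_N$ and $\chi:=\chi_{W_\lambda}$. For a real, even, square summable sequence $\eta$ on $2\pi\Z^3\setminus\{0\}$, let
\[
\bB(\eta):=\tfrac12\sum_p\eta_p\big(\ad_p\ad_{-p}-a_pa_{-p}\big)\,.
\]
Then $\chi=\e^{\bB(\mu)}\Omega$ with $\e^{4\mu_p}=p^2/(p^2+\lambda^2)$. Let $\bB_N(\eta)$ be defined like $\bB(\eta)$, with $b_p=(1-\cN/N)_+^{1/2}a_p$ in place of $a_p$.

We use two results of Boccato, Brennecke, Cenatiempo and Schlein, which hold under Assumption~\ref{ass:V}. The first is the bound $\norm{\cN\chi_N}\le C$ \cite[Section~4 and Lemma~2.1]{BBCS}. The second is the norm approximation from \cite[Section~6]{BBCS}, whose ingredients are collected in \cite[Section~2]{RS}. For a suitable phase of $\Psi_N$,
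\begin{equation}\label{eq:BBCS}
\big\|\chi_N-\e^{\bB_N(\eta)}\e^{\mathbb A}\e^{\bB_N(\tau)}\Omega\big\|\le CN^{-1/8}\,.
\end{equation}
Up to a sign that plays no role here,
\[
\mathbb A=N^{-1/2}\sum_{|r|>\sqrt N\ge|v|>0}\eta_r\,b^\dagger_{r+v}b^\dagger_{-r}\big(\sinh(\eta_v)b^\dagger_{-v}+\cosh(\eta_v)b_v\big)-\mathrm{h.c.}
\]
The $N$-dependent sequences $\eta$ and $\tau$ satisfy $|\eta_p|+|\tau_p|\le C|p|^{-2}$ and
\begin{equation}\label{eq:etatau}
\e^{4(\eta_p+\tau_p)}=\frac{p^2}{p^2+2\int V(x)f_N(x)\,\e^{-\ii p\cdot x/N}\dd x}\,,
\end{equation}
for a function $0\le f_N\le1$ with $|\int Vf_N-8\pi\fa|\le C/N$. Equation \eqref{eq:etatau} is the definition $\tanh(2\tau_p)=-G_p/F_p$ of these papers, solved for $\tau_p$.

\begin{lemma}\label{lem:known}
We have $\norm{\chi_N-\chi}\le CN^{-1/8}$ and $\lr{\chi_N,\dG(|p|^{1/10})\chi_N}\le C$.
\end{lemma}

\begin{proof}
The number operator bounds for creation and annihilation operators give
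\[
\norm{(\bB_N(\eta)-\bB(\eta))\xi}\le CN^{-1}\norm{(\cN+1)^2\xi}\,,\qquad
\norm{\mathbb A\xi}\le CN^{-1/2}\norm{(\cN+1)^{3/2}\xi}\,,
\]
and the first estimate also holds for $\tau$. For the second one, note that $\eta_r\sinh\eta_v$ is square summable, and that the map $e_v\mapsto\sum_r\eta_r\,e_{r+v}\otimes e_{-r}$ on plane waves has norm at most $\norm\eta$. Moments of $\cN$ stay bounded under $\e^{t\bB(\eta)}$ and $\e^{t\bB(\tau)}$ for $|t|\le1$, and these unitaries commute. By Duhamel's formula, the approximating vector in \eqref{eq:BBCS} thus equals $\e^{\bB(\eta+\tau)}\Omega+O(N^{-1/2})$.

By \eqref{eq:etatau}, $|\eta_p+\tau_p-\mu_p|\le C/(N|p|)$ for $|p|\le\sqrt N$. For the remaining $p$, the bound is $C|p|^{-2}$. Hence $\norm{\eta+\tau-\mu}\le CN^{-1/4}$, and the first claim follows.

Let $\cN_R$ count the particles with $|p|>R$. For $1\le R\le N$,
\[
\lr{\chi_N,\cN_R\chi_N}\le\sum_{|p|>R}\sinh^2\mu_p+\norm{\chi_N-\chi}\big(\norm{\cN\chi_N}+\norm{\cN\chi}\big)\le CR^{-1/8}\,.
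\]
For $R>N$, the left side is at most $CN/R^2\le C/R$, because the kinetic energy of $\Psi_N$ is bounded by $\lr{\varphi^{\otimes N},H_N\varphi^{\otimes N}}\le CN$. Summation over dyadic $R$ gives the second claim.
\end{proof}

\section{Physical picture}\label{sec:picture}

\subsection{Entanglement of the product state}

For the ideal gas, the ground state is $\varphi^{\otimes N}$. Its component with $N_A=n$ is a multiple of the product $|n\rangle_{\varphi_A}\otimes|N-n\rangle_{\varphi_B}$. The entanglement entropy is therefore the Shannon entropy of the binomial distribution \cite{Si,KRS,DY},
\begin{equation}
S(\omega_A)=\tfrac12\ln\big(2\pi\e N\theta(1-\theta)\big)+o(1)\,.
\end{equation}
This agrees with \eqref{eq:general} for $\lambda=0$. There is no area term, and the logarithm is $\frac12\ln(\rho L^3)$ instead of $\frac12\ln(\rho_sL^2/c)$.

\subsection{Number fluctuations in the interacting gas}

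After conjugation with $U_{N,\varphi}$, the observable $(N_A-\theta N)/\sqrt{2N\theta(1-\theta)}$ equals $\sx(u)$ to leading order. This identification of one-body fluctuations with field operators underlies the central limit theorem of Rademacher and Schlein \cite{RS} and, for mean-field interactions, the Edgeworth expansion of Bo{\ss}mann and Petrat \cite{BP}. These results test the distribution on the scale $\sqrt N$. The entropy depends on the probability of each single value of $N_A$, and on the state that remains after $N_A$ has been measured. Proposition~\ref{prop:local} provides the identification in this local, vector-valued form.

\subsection{Tower of states}

According to \eqref{eq:tower}, $\omega_A$ is asymptotically the Gibbs state, at temperature one, of
\begin{equation}
\frac{(N_A-\theta N)^2}{2I}+\sum_j\epsilon_j\ad_ja_j\,,\qquad I=Nv_A\,.
\end{equation}
This is the form of the entanglement Hamiltonian predicted in \cite{MG} and seen numerically for lattice bosons in \cite{AHL}. For the slab,
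\begin{equation}
\lambda v_A=\frac2\pi\sum_{n\ge1}\frac{1-\cos(2\pi n\ell)}{n\sqrt{1+(2\pi n/\lambda)^2}}=\frac2\pi\ln\lambda+O(1)\,.
\end{equation}
Thus $I=\frac{\rho_s}{2\pi c}|\partial A|(\ln\lambda+O(1))$, again as predicted in \cite{MG}. In particular, the number fluctuations contribute $\frac12\ln\ln\lambda$ to the entropy. Proposition~\ref{prop:zero} shows that the oscillators cancel this term.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

\subsubsection{Determinants}

We write $\norm{\cdot}_1$ for the trace norm and use the following standard facts (see \cite{Sim}). The Fredholm determinant is continuous in trace norm, and $|\det(1+X)|\le\e^{\norm X_1}$. If $X_n$ converges in trace norm and $Y_n$, $Y_n^*$ converge strongly, then $X_nY_n$ and $Y_nX_n$ converge in trace norm. Ordered singular values satisfy $\sum_j|s_j(X)-s_j(Y)|\le\norm{X-Y}_1$.

The numbers $\sigma_j$ in \eqref{eq:Sigma} have two further descriptions. First, they are the singular values of $P_1P_2$, where $P_i$ is the orthogonal projection onto $W^{1/2}\fk_i$. Second, if $\fk_1\oplus\fk_2$ is the whole space, the Schur complement formula shows that
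\begin{equation}\label{eq:T}
T:=-W_{12}(W^{-1})_{21}=W_{11}(W^{-1})_{11}-1
\end{equation}
is similar to $(1-\Sigma\Sigma^*)^{-1}-1$. Its eigenvalues are therefore $\nu_j^2-1\ge0$. Direct integration gives $h(\nu)=\frac12\int_0^1\ln\frac{\nu^2-z^2}{1-z^2}\dd z$; related representations are used in \cite{CH}. Consequently,
\begin{align}
\cE&=\frac12\int_0^1\ln\det\Big(1+\frac T{1-z^2}\Big)\dd z\,,\label{eq:rep1}\\
\cE&=-\frac12\ln\det(1-P_1P_2P_1)+\frac12\int_0^1\ln\det\Big(1+\frac{z^2}{1-z^2}P_1P_2P_1\Big)\dd z\,.\label{eq:rep2}
\end{align}
The second formula does not require $\fk_1\oplus\fk_2$ to be the whole space.

\subsubsection{Elliptic functions}

Let $\kappa,\kappa'\in(0,1)$ with $\kappa^2+\kappa'^2=1$. We denote by $K,K'$ and $\mathsf E,\mathsf E'$ the corresponding complete elliptic integrals of the first and second kind. The Jacobi functions have modulus $\kappa$, and the classical formulas quoted below can be found in \cite{WW,DLMF}. Let $Y$ be the operator on $L^2(0,K)$ with kernel
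\begin{equation}\label{eq:Y}
Y(y,y')=\frac{\kappa^2}\pi\,\frac{\cd y\;\sd y'}{\nd y+\nd y'}\,.
\end{equation}
It will describe the entanglement across a single boundary point. Up to a Landen transformation, the spectrum in the next lemma is the one that Peschel and Chung \cite{PC} found for the harmonic half-chain by corner transfer matrices. The summation is as in \cite{Pe}.

\begin{lemma}\label{lem:elliptic}
With $\xi_n=(n+\frac12)\pi/K$,
\begin{equation}\label{eq:SVD}
Y(y,y')=\frac2K\sum_{n\ge0}\frac{\cos(\xi_ny)\sin(\xi_ny')}{\sinh(2K'\xi_n)}\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:Estar}
E_*(\kappa'):=\sum_{n\ge0}h\big(\coth(2K'\xi_n)\big)=\frac{(1+\kappa'^2)KK'}{6\pi}-\frac1{12}\ln\frac{16\kappa'}{\kappa^2}\,.
\end{equation}
In particular, $E_*(\kappa')=-\frac16\ln(2\kappa')+o(1)$ as $\kappa'\to0$.
\end{lemma}

\begin{proof}
Put $v=K-y$ and $v'=K-y'$. Let $s,c,d$ and $s',c',d'$ be the values of $\sn,\cn,\dn$ at $v$ and $v'$. Then $\pi Y=\kappa^2sc'/(d+d')$. The addition formulas
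\[
\ns(v\pm v')=\frac{sc'd'\mp s'cd}{s^2-s'^2}\,,\qquad \ds(v\pm v')=\frac{sdc'\mp s'd'c}{s^2-s'^2}
\]
and $d'^2-d^2=\kappa^2(s^2-s'^2)$ give $2\pi Y=(\ns-\ds)(v+v')+(\ns-\ds)(v-v')$. Subtracting the Fourier series of $\ns$ and $\ds$, we find
\[
(\ns-\ds)(v)=\frac{2\pi}K\sum_{n\ge0}\frac{\sin(\xi_nv)}{\sinh(2K'\xi_n)}\,,
\]
which yields \eqref{eq:SVD}.

Let $q=\e^{-\pi K'/K}$. The $n$-th summand in \eqref{eq:Estar} is $-\ln(1-x)-\frac{x\ln x}{1-x}$ with $x=q^{4n+2}$. Hence $E_*=-\mathcal P+q\ln q\;\partial_q\mathcal P$, where $\mathcal P=\sum_{n\ge0}\ln(1-q^{4n+2})$. Jacobi's product formulas give $\e^{24\mathcal P}=256\,q^2\kappa'^2/\kappa^4$, and $q\,\partial_q\kappa^2=(2\kappa\kappa'K/\pi)^2$. This proves \eqref{eq:Estar}. The last claim follows from $K=\ln(4/\kappa')+o(1)$ and $K'=\pi/2+O(\kappa'^2)$.
\end{proof}

\subsection{Strategy of proof}

We first consider the limit $N\to\infty$, where constants may depend on $V$ and $A$. Let
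\[
\delta:=\big(2N\theta(1-\theta)\big)^{-1/2}\,,\qquad x_n:=(n-\theta N)\delta\,.
\]
We define $J_N:\cF(\fh_\perp)\to L^2(\R;\cG)$ by
\begin{equation}
(J_N\xi)(x):=\delta^{-1/2}\big(U_{n,\varphi_A}\otimes U_{N-n,\varphi_B}\big)\,1_{\{N_A=n\}}\,U_{N,\varphi}^*\,\xi
\end{equation}
for $x\in[x_n,x_{n+1})$, $0\le n\le N$, and by zero for all other $x$. This map is isometric on $\{\cN\le N\}$ and vanishes on $\{\cN>N\}$. Put
\[
F_N:=J_N\chi_N\,,\qquad \varrho_N(x):=\norm{F_N(x)}_\cG^2\,.
\]
For $F\in\cG\setminus\{0\}$, let $\omega_F$ be the reduced state of $F/\norm F$ on $\cF(\fh_A)$, and let $\bar S(F):=\norm F^2S(\omega_F)$, $\bar S(0):=0$. The state $\omega_A$ is block diagonal, and $U_{n,\varphi_A}\otimes U_{N-n,\varphi_B}$ preserves Schmidt coefficients. This gives the exact identity
\begin{equation}\label{eq:split}
S_N(A)=\ln\frac1\delta-\int\varrho_N\ln\varrho_N\dd x+\int\bar S(F_N(x))\dd x\,.
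\end{equation}
The two integrals are controlled by the following propositions, in which we use the identification \eqref{eq:ident}.

\begin{proposition}\label{prop:local}
As $N\to\infty$, $F_N\to\chi$ in $L^2(\R;\cG)$. Moreover, $\varrho_N\le C$ and $\int x^2\varrho_N\dd x\le C$.
\end{proposition}

\begin{proposition}\label{prop:entropy}
We have $\lim_{N\to\infty}\int\bar S(F_N(x))\dd x=\cE_A<\infty$.
\end{proposition}

Next, let $A=A_\ell$. In this part, constants depend only on $\ell$. Let $I_1=(-\ell/2,\ell/2)\subset\T$ and let $I_2$ be the complementary open arc. For $0<m<M$, let $W_{m,M}$ be the multiplier $\sqrt{(p^2+M^2)/(p^2+m^2)}$ on $L^2(\T)$. We define $W_{0,\lambda}$ by the same formula for $p\ne0$, and give it the value $\lambda$ at $p=0$. With $L^2_0$ denoting functions of integral zero, put
\[
E(m,M):=\cE\big(W_{m,M};L^2(I_1),L^2(I_2)\big)\,,\qquad E_0(\lambda):=\cE\big(W_{0,\lambda};L_0^2(I_1),L_0^2(I_2)\big)\,.
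\]
A Fourier decomposition in the two transverse variables gives
\begin{equation}\label{eq:modes}
\cE_A=E_0(\lambda)+\sum_{k\in2\pi\Z^2\setminus\{0\}}E\big(|k|,\sqrt{k^2+\lambda^2}\big)\,.
\end{equation}
For $k\neq0$, the two boundary points of $I_1$ contribute almost independently.

\begin{proposition}\label{prop:massive}
There are $C,c>0$ such that, for all $1\le m<M$,
\begin{equation}
|E(m,M)-2E_*(m/M)|\le C\e^{-cm}\,.
\end{equation}
For each $m\ge1$, the limit $\Delta_\ell(m):=\lim_{M\to\infty}\big(E(m,M)-2E_*(m/M)\big)$ exists.
\end{proposition}

The term $k=0$ has to be combined with the entropy of the particle number.

\begin{proposition}\label{prop:zero}
The limit $\gamma_0(\ell):=\lim_{\lambda\to\infty}\big(\frac12\ln(\lambda v_A)+E_0(\lambda)-E(1,\lambda)\big)$ exists and is finite.
\end{proposition}

It then remains to sum the explicit contributions.

\begin{proposition}\label{prop:sum}
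There is a constant $c_*\in\R$ such that, as $\lambda\to\infty$,
\begin{equation}
\sum_{k\in2\pi\Z^2\setminus\{0\}}E_*\Big(\frac{|k|}{\sqrt{k^2+\lambda^2}}\Big)=\frac{4\ln2-1}{96\pi}\,\lambda^2-\frac16\ln\lambda+c_*+o(1)\,.
\end{equation}
\end{proposition}

\subsection{Proofs of the propositions}

\subsubsection{Proof of Proposition \ref{prop:local}}

The operator $n_A:=\ad(\varphi_A)a(\varphi_A)$ can be written as
\begin{equation}\label{eq:nA}
n_A=\theta\,\ad(\varphi)a(\varphi)+(1-\theta)\,\ad(u)a(u)+\sqrt{\theta(1-\theta)}\,\big(\ad(u)a(\varphi)+\mathrm{h.c.}\big)\,.
\end{equation}

\noindent\textbf{Convergence.} By Lemma~\ref{lem:known} and $\norm{J_N}\le1$, it suffices to show $J_N\xi\to\xi$ on a total set. Take $\xi=|j\rangle_u\otimes g$, where $g\in\cG$ has $k_A$ particles in $\fh_A$ and $k_B$ particles in $\fh_B$. Let $N'=N-k_A-k_B$ and expand
\[
|N'-j\rangle_\varphi\otimes|j\rangle_u=\sum_{r=0}^{N'}c_j(r)\,|r\rangle_{\varphi_A}\otimes|N'-r\rangle_{\varphi_B}\,.
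\]
Then $(J_N\xi)(x)=\delta^{-1/2}c_j(n-k_A)\,g$ on $[x_n,x_{n+1})$. The $c_j$ are Krawtchouk functions, and we recall their classical limit. Since $c_0^2$ is the binomial distribution, the de Moivre--Laplace theorem gives $\delta^{-1/2}c_0(n-k_A)\to\pi^{-1/4}\e^{-x^2/2}$ for fixed $x$. By \eqref{eq:nA},
\[
\frac{r-\theta N'-(1-2\theta)j}{\sqrt{\theta(1-\theta)}}\,c_j(r)=\sqrt{(j+1)(N'-j)}\,c_{j+1}(r)+\sqrt{j(N'-j+1)}\,c_{j-1}(r)\,.
\]
After division by $\sqrt{2N}$, this converges to the recursion $x\psi_j=\sqrt{(j+1)/2}\,\psi_{j+1}+\sqrt{j/2}\,\psi_{j-1}$ of the Hermite functions. By induction in $j$, we get $J_N\xi\to\xi$ pointwise. Since $\norm{J_N\xi}=\norm\xi$ for large $N$, the convergence holds in $L^2$.

\medskip
\noindent\textbf{Uniform bounds.} From \eqref{eq:nA}, $\ad(\varphi)a(\varphi)=N-\cN$ and $\norm{\cN\Psi_N}\le C$, we obtain
\begin{equation}\label{eq:nAvar}
\norm{(n_A-\theta N)\Psi_N}\le C\sqrt N\,.
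\end{equation}
The operator $N_A-n_A$ counts the particles in $\fh_A$, so $\norm{(N_A-n_A)\Psi_N}\le\norm{\cN\Psi_N}\le C$. This proves $\int x^2\varrho_N\dd x\le C$.

For $n\in\Z$, let $\Psi^{(n)}=1_{\{N_A=n\}}\Psi_N$ and $s_n=\norm{\Psi^{(n)}}$. We have
\[
\Big|\norm{a(\varphi_A)\Psi^{(n)}}-\sqrt{\theta N}s_n\Big|\le\big\|(\sqrt{n_A}-\sqrt{\theta N})\Psi^{(n)}\big\|\le\frac{\norm{(n_A-\theta N)\Psi^{(n)}}}{\sqrt{\theta N}}\,.
\]
As $n_A$ commutes with $N_A$, \eqref{eq:nAvar} shows that this sequence is bounded in $\ell^2(\Z)$, uniformly in $N$. The same holds with $\varphi_B$ and $1-\theta$ in place of $\varphi_A$ and $\theta$. By \eqref{eq:u}, the component of $a(u)\Psi_N$ with $N_A=n$ is
\[
\sqrt{1-\theta}\,a(\varphi_A)\Psi^{(n+1)}-\sqrt\theta\,a(\varphi_B)\Psi^{(n)}\,.
\]
Since $\norm{a(u)\Psi_N}\le C$, the triangle inequality gives $N\sum_n(s_{n+1}-s_n)^2\le C$. Hence
\[
\sup_ns_n^2\le\sum_n|s_{n+1}-s_n|(s_{n+1}+s_n)\le CN^{-1/2}\,,
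\]
which is the bound $\varrho_N\le C$. \qed

\subsubsection{Proof of Proposition \ref{prop:entropy}}

We adapt the usual proof that the entropy is continuous under an energy constraint \cite{We}. The constraint has to refer to $\fh_A$ alone.

Put $s=1/20$ and $s'=1/100$. By the H\"older and Sobolev inequalities and Assumption~\ref{ass:A},
\[
\int_{|h|\le1}\frac{\mathrm dh}{|h|^{3+2s'}}\int_{A\triangle(A+h)}|g|^2\dd x\le C\norm g_{H^s}^2\int_{|h|\le1}\frac{|h|^{2s/3}}{|h|^{3+2s'}}\dd h\le C\norm g_{H^s}^2\,.
\]
Hence multiplication by $1_A$ is bounded from $H^s(\Lambda)$ to $H^{s'}(\Lambda)$, and so is the orthogonal projection onto $\fh_A$. In particular, the closed form $\norm g^2_{H^{s'}(\Lambda)}$ is densely defined on $\fh_A$. Let $G$ be the associated operator. By the min-max principle, its $j$-th eigenvalue is at least $c\,j^{2s'/3}$. Thus $Z_\beta:=\Tr\e^{-\beta\dG(G)}$ is finite for all $\beta>0$.

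On vectors with fixed $k_A$ and $k_B$, the map $J_N$ acts as the identity on the factor $\cG$. Lemma~\ref{lem:known} therefore gives
\begin{equation}\label{eq:energy}
\int\lr{F_N(x),\dG(G)F_N(x)}\dd x=\lr{\chi_N,\dG(G)\chi_N}\le C\lr{\chi_N,\dG(|p|^{2s})\chi_N}\le C_1\,.
\end{equation}
It suffices to prove the claim along subsequences for which $F_N(x)\to\chi(x)$ almost everywhere. By Fatou's lemma, the bound $C_1$ also holds for $\chi$. For $F\in\cG$ of finite energy,
\[
D_\beta(F):=\beta\lr{F,\dG(G)F}+\norm F^2\ln Z_\beta-\bar S(F)
\]
is $\norm F^2$ times the relative entropy of $\omega_F$ with respect to $Z_\beta^{-1}\e^{-\beta\dG(G)}$. Both $\bar S$ and $D_\beta$ are non-negative and lower semicontinuous in $F$. In particular, $\int\bar S(\chi)\dd x$ is finite. Fatou's lemma for $\bar S$ and for $D_\beta$, together with \eqref{eq:energy}, yields
\[
\int\bar S(\chi)\dd x\le\liminf_N\int\bar S(F_N)\dd x\le\limsup_N\int\bar S(F_N)\dd x\le\int\bar S(\chi)\dd x+\beta C_1\,.
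\]
Now let $\beta\to0$.

To compute the limit, apply Lemma~\ref{lem:QF}(b) with $\fk'=\fh_A\oplus\fh_B$ and write $w=w_A\oplus w_B$. The unitary $\e^{\ii x\spp(w)}=\e^{\ii x\spp(w_A)}\otimes\e^{\ii x\spp(w_B)}$ does not change the entanglement. Hence $\bar S(\chi(x))=f(x)\,\cE_A$ by Lemma~\ref{lem:QF}(a). \qed

\subsubsection{Proof of Proposition \ref{prop:massive}}

\noindent\textbf{Step 1: Reduction to the branch cut.} As a function of $p^2$, the symbol of $W=W_{m,M}$ is analytic outside $[-M^2,-m^2]$ and tends to $1$ at infinity. Cauchy's formula gives
\begin{equation}\label{eq:Stieltjes}
W^{\pm1}=1\pm\frac1\pi\int_m^Mg(t)^{\pm1}\,\frac{2t}{p^2+t^2}\dd t\,,\qquad g(t):=\sqrt{\frac{M^2-t^2}{t^2-m^2}}\,.
\end{equation}
Let $l_1=\ell/2$ and $l_2=(1-\ell)/2$. We parametrize $I_i$ by the signed distance $x_i\in(-l_i,l_i)$ from its midpoint, and define
\begin{gather*}
e^+_{i,t}(x_i)=\frac{\cosh(tx_i)}{\sqrt2\cosh(tl_i)}\,,\qquad e^-_{i,t}(x_i)=\frac{\sinh(tx_i)}{\sqrt2\sinh(tl_i)}\,,\\
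f_i^+(t)=t\tanh(tl_i)\,,\qquad f_i^-(t)=t\coth(tl_i)\,,\qquad d^\pm(t)=\frac{2t}{f_1^\pm(t)+f_2^\pm(t)}\,.
\end{gather*}
The integral kernel of $2t/(p^2+t^2)$ between $I_1$ and $I_2$ is
\[
\frac{\cosh(t(x_1-x_2))}{\sinh(t/2)}=d^+(t)\,e^+_{1,t}(x_1)e^+_{2,t}(x_2)-d^-(t)\,e^-_{1,t}(x_1)e^-_{2,t}(x_2)\,.
\]
The operator \eqref{eq:T} thus splits into an even and an odd part, $T^+\oplus T^-$. We fix one parity and omit the superscript until Step~4. Green's identity gives
\[
\lr{e_{i,t},e_{i,t'}}=\frac{f_i(t)-f_i(t')}{t^2-t'^2}\,.
\]
Let $Y_i$ be the operator on $L^2(m,M)$ with kernel $\pi^{-1}g(t)^{1/2}\lr{e_{i,t},e_{i,t'}}g(t')^{-1/2}$. Define bounded operators $B_{\pm1}:L^2(m,M)\to L^2(I_1)$ by $B_{\pm1}\phi=\pi^{-1/2}\int g(t)^{\pm1/2}\phi(t)\,e_{1,t}\dd t$. By \eqref{eq:Stieltjes}, $T=B_1\,dY_2d\,B_{-1}^*$, and $B_{-1}^*B_1=Y_1^*$. The $Y_i$ are trace class, as we shall see in Step~3, so
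\begin{equation}\label{eq:detT}
\det(1+\zeta^2T)=\det(1+\zeta^2\,dY_2\,dY_1^*)\,.
\end{equation}

\noindent\textbf{Step 2: Elliptic coordinates.} Let $\kappa'=m/M$ and substitute $t=m\nd y$ with $y\in(0,K)$. Then
\[
\sqrt{M^2-t^2}=M\kappa\cd y\,,\qquad\sqrt{t^2-m^2}=m\kappa\sd y\,,\qquad\frac{\mathrm dt}{\mathrm dy}=m\kappa^2\sd y\,\cd y\,.
\]
Under the induced unitary map, $Y_i$ becomes $Y+R_i$, with $Y$ from \eqref{eq:Y} and
\begin{equation}
R_i(y,y')=\frac{m\kappa^2}\pi\cd y\;\sd y'\;\frac{r_i(t)-r_i(t')}{t^2-t'^2}\,,\qquad r_i(t):=f_i(t)-t\,.
\end{equation}
We regard these as operators on $L^2(0,\infty)$, with kernels extended by zero and with $d=1$ for $y>K$. If $M\to\infty$ at fixed $m$, then $K\to\infty$ and $K'\to\pi/2$, while $\cd,\sd,\nd$ converge pointwise to $1,\sinh,\cosh$.

We claim that, uniformly in $M$,
\begin{equation}\label{eq:growth}
t\ge\tfrac m2\,\e^{y/5}\qquad(0<y<K)\,.
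\end{equation}
Indeed, $\mathrm dy=(1-t^2/M^2)^{-1/2}(t^2-m^2)^{-1/2}\dd t$. On an interval $[t_1,t_2]\subset[m,M]$ with $t_2\le2t_1$, this density increases if $(m,M)$ is replaced by $(t_1,t_2)$. Its integral then becomes the complete elliptic integral with complementary modulus $t_1/t_2\ge\frac12$, which is at most $\pi$. Hence $y\le\pi(1+\log_2(t/m))$, and \eqref{eq:growth} follows.

\medskip
\noindent\textbf{Step 3: The relative determinant.} Define
\[
\bY=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix},\qquad\mathbb X=\begin{pmatrix}0&R_2\\-R_1^*&0\end{pmatrix},\qquad\bG=\zeta\bY(1+\zeta\bY)^{-1}\,,
\]
for $\zeta\neq0$ with $|\arg\zeta|\le\pi/3$. The right side of \eqref{eq:detT} equals $\det(1+\zeta d(\bY+\mathbb X))$. We divide by $\det(1+\zeta\bY)=\det(1+\zeta^2YY^*)$ and conjugate with the weight $\vartheta(y)=\e^{-y/10}$. This gives
\begin{equation}\label{eq:ratio}
\frac{\det(1+\zeta^2T)}{\det(1+\zeta^2YY^*)}=\det(1+\mathcal Z)
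\end{equation}
with
\[
\mathcal Z=\vartheta^{-2}(d-1)\,(\vartheta\bG\vartheta)+\zeta d\,(\vartheta^{-1}\mathbb X\vartheta^{-1})\,(\vartheta^2-\vartheta\bG\vartheta)\,.
\]
We estimate the factors one by one. Convergence refers to $M\to\infty$ with $m$ and $\zeta$ fixed.

First, $|d(t)-1|\le C\e^{-ct}$ for $t\ge1$. By \eqref{eq:growth}, the function $\vartheta^{-2}(d-1)$ is bounded by $C\e^{-cm}$, with a smaller $c$. It converges pointwise, hence strongly as an operator, and so does $d$.

Second, let $\mathcal C$ be the positively oriented boundary of the sector $|\arg(\tau-m/2)|\le\pi/4$. In this sector, $r_i$ is analytic and $|r_i(\tau)|\le C\e^{-c|\tau|}$. By the residue theorem,
\[
R_i(y,y')=\frac1{\ii\pi^2}\int_{\mathcal C}\tau\,r_i(\tau)\;\frac{\kappa\cd y}{\tau^2-t^2}\;\frac{m\kappa\sd y'}{\tau^2-t'^2}\dd\tau\,.
\]
For $\tau\in\mathcal C$ and $t\ge m$, we have $|\tau^2-t^2|\ge t^2/3$. The two fractions are therefore bounded by $3/t$ and $3/t'$. By \eqref{eq:growth}, after multiplication by $\vartheta^{-1}$ each of them is dominated by $6\vartheta\in L^2(0,\infty)$, and they converge pointwise. Thus $\vartheta^{-1}R_i\vartheta^{-1}$ is an integral of rank-one operators. It has trace norm at most $C\e^{-cm}$ and converges in trace norm.

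Third, by \eqref{eq:SVD}, the vectors $\phi_\xi=1_{(0,K)}(\cos\xi y,\,\ii\sin\xi y)$ with $\xi=\xi_n$, $n\in\Z$, diagonalize $\bY$. We obtain
\[
\vartheta\bG\vartheta=\frac1K\sum_{n\in\Z}\frac{\ii\zeta}{\sinh(2K'\xi_n)+\ii\zeta}\;|\vartheta\phi_{\xi_n}\rangle\langle\vartheta\phi_{\xi_n}|\,.
\]
Here $\norm{\vartheta\phi_\xi}^2\le5$. Since $2K'\ge\pi$ and $|\arg\zeta|\le\pi/3$, the coefficient is bounded by
\[
2\min\big\{1,|\zeta|/|\sinh\pi\xi_n|\big\}\le2|\zeta|^{1/4}|\sinh\pi\xi_n|^{-1/4}\,.
\]
Comparing the sum with an integral, we get $\norm{\vartheta\bG\vartheta}_1\le C|\zeta|^{1/4}$. Furthermore, the sum is a Riemann sum with mesh $\pi/K\to0$. As a trace class valued function of $\xi$, the summand decays exponentially, uniformly in $M$, and converges uniformly to a continuous function. Hence $\vartheta\bG\vartheta$ converges in trace norm.

Altogether, $\mathcal Z$ converges in trace norm, and
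\begin{equation}\label{eq:Z}
\norm{\mathcal Z}_1\le\alpha\big(|\zeta|^{1/4}+|\zeta|^{5/4}\big)\,,\qquad\alpha:=C\e^{-cm}\,.
\end{equation}

\noindent\textbf{Step 4: A two-sided bound.} The operators $T$ and $YY^*$ have non-negative spectrum, so \eqref{eq:ratio} has no zeros or poles for $\operatorname{Re}\zeta>0$. Thus $\Phi(\zeta):=\ln|\det(1+\mathcal Z)|$ is harmonic, and it is bounded above by the right side of \eqref{eq:Z}. Since $\cos(5\pi/12)>1/4$, the harmonic function
\[
H(\zeta):=4\alpha\operatorname{Re}\big(\zeta^{1/4}+\zeta^{5/4}\big)-\Phi(\zeta)
\]
is non-negative for $|\arg\zeta|<\pi/3$. Fix $\zeta_0\in(0,1]$, depending only on $\ell$, at which the right side of \eqref{eq:Z} is at most $\frac12$ for all $m\geq1$. At this point, $|\Phi|\le2\norm{\mathcal Z}_1\le4\alpha$, and hence $H(\zeta_0)\le12\alpha$.

The map $\zeta\mapsto\zeta^{3/2}$ takes the sector onto the right half-plane. Harnack's inequality therefore gives $H(\zeta)\le(\zeta/\zeta_0)^{3/2}H(\zeta_0)$ for real $\zeta\ge\zeta_0$. We conclude that
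\begin{equation}\label{eq:Phi}
|\Phi(\zeta)|\le C\e^{-cm}\zeta^{3/2}\qquad(\zeta\ge1)\,.
\end{equation}
In particular, the limit of $\det(1+\mathcal Z)$ is not zero, so $\Phi(\zeta)$ converges. Restoring the parity, we obtain from \eqref{eq:rep1} and Lemma~\ref{lem:elliptic}
\[
E(m,M)-2E_*(m/M)=\frac12\int_0^1(\Phi^++\Phi^-)\big((1-z^2)^{-1/2}\big)\dd z\,.
\]
Since $(1-z^2)^{-3/4}$ is integrable, both claims follow from \eqref{eq:Phi} and dominated convergence. \qed

\subsubsection{Proof of Proposition \ref{prop:zero}}

Let $\lambda\ge2$, and abbreviate $W=W_{1,\lambda}$ and $\widetilde W=W_{0,\lambda}$. Then $\widetilde W=W(1+R)$, where $R$ is the multiplier $\sqrt{1+p^{-2}}-1$ for $p\ne0$ and $0$ for $p=0$. The operator $R$ is non-negative, trace class and independent of $\lambda$. For $i=1,2$, let $P_i$, $\widetilde P_i$ and $Q_i$ be the orthogonal projections onto
\[
W^{1/2}L^2(I_i)\,,\qquad\widetilde W^{1/2}L^2(I_i)\,,\qquad\widetilde W^{1/2}L^2_0(I_i)\,,
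\]
respectively. All limits below are for $\lambda\to\infty$.

\medskip
\noindent\textbf{Step 1: The projections converge.} Let $D=(1+p^2)^{1/4}$, and take $f\in C_c^\infty(I_1)$ and $g\in C_c^\infty(I_2)$. The vector $(W/\lambda)^{1/2}f$ lies in the range of $P_1$ and tends to $D^{-1}f$. The vector $(W/\lambda)^{-1/2}g$ lies in the kernel of $P_1$ and tends to $Dg$. Hence $P_1$ converges on all vectors $D^{-1}f+Dg$.

These vectors are dense. Indeed, if $\phi$ is orthogonal to all of them, then $D^{-1}\phi\in H^{1/2}(\T)$ is supported in $\overline{I_2}$. By dilation and mollification, it is the $H^{1/2}$-limit of functions $g_n\in C_c^\infty(I_2)$, and $\norm\phi^2=\lim\lr{\phi,Dg_n}=0$. So $P_1$ converges strongly, and likewise $P_2$.

The formula
\[
\widetilde P_i=(1+R)^{1/2}P_i(1+P_iRP_i)^{-1}P_i(1+R)^{1/2}
\]
now shows that $\widetilde P_i-P_i$ converges in trace norm. The constant function satisfies $\widetilde W1=\lambda1$, and $\norm{\widetilde W}=\lambda$. Consequently,
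\begin{equation}\label{eq:bi}
Q_i=\widetilde P_i-\frac{|\widetilde P_i1\rangle\langle\widetilde P_i1|}{b_i}\,,\qquad b_i:=\norm{\widetilde P_i1}^2=\lambda\lr{1_{I_i},(\widetilde W_{ii})^{-1}1_{I_i}}\ge|I_i|\,.
\end{equation}
Thus $b_i$ has a positive limit, and $Q_i-P_i$ converges in trace norm.

\medskip
\noindent\textbf{Step 2: The integral in \eqref{eq:rep2}.} For $x\ge0$,
\[
\frac{\det(1+xQ_1Q_2Q_1)}{\det(1+xP_1P_2P_1)}=\det\Big(1+x(Q_1Q_2Q_1-P_1P_2P_1)(1+xP_1P_2P_1)^{-1}\Big)
\]
converges by Step~1. The function $s\mapsto\ln(1+xs^2)$ has Lipschitz constant $\sqrt x$. The logarithm of the quotient is therefore bounded in absolute value by $\sqrt x\,\norm{Q_1Q_2-P_1P_2}_1\le C\sqrt x$. For $x=z^2/(1-z^2)$, this bound is integrable over $z\in(0,1)$. Hence the difference of the integral terms of $E_0(\lambda)$ and $E(1,\lambda)$ has a finite limit.

\medskip
\noindent\textbf{Step 3: The first term in \eqref{eq:rep2}.} The operators $W-1$ and $\widetilde W-1$ are trace class. By the Schur complement formula,
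\[
\det(1-P_1P_2P_1)=\frac{\det W}{\det W_{11}\det W_{22}}\,.
\]
The same formula holds for $\det(1-Q_1Q_2Q_1)$, with the compressions of $\widetilde W$ to $L_0^2(I_1)\oplus L_0^2(I_2)$ and to $L_0^2(I_i)$. We evaluate these by Jacobi's identity $\det(X|_{\mathcal V^\perp})=\det X\cdot\det(X^{-1}|_{\mathcal V})$, where $\mathcal V$ has finite dimension and the bar denotes compression. Taking $\mathcal V=\operatorname{span}\{1,u\}$ and $\mathcal V=\C1_{I_i}$, and using \eqref{eq:bi}, we find
\[
\det\widetilde W|_{L_0^2(I_1)\oplus L_0^2(I_2)}=\frac{v_A}{\lambda|I_1||I_2|}\det\widetilde W\,,\qquad\det\widetilde W|_{L_0^2(I_i)}=\frac{b_i}{\lambda|I_i|}\det\widetilde W_{ii}\,.
\]
Moreover, $\det\widetilde W_{ii}=\det W_{ii}\cdot\det(1+P_iRP_i)$, because $W^{1/2}W_{ii}^{-1/2}$ maps $L^2(I_i)$ isometrically onto the range of $P_i$. Together,
\[
\frac{\det(1-Q_1Q_2Q_1)}{\det(1-P_1P_2P_1)}=\lambda v_A\cdot\frac{\det(1+R)}{b_1b_2\,\det(1+P_1RP_1)\det(1+P_2RP_2)}\,.
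\]
By Step~1, the last fraction has a limit in $(0,\infty)$. In \eqref{eq:rep2}, the factor $\lambda v_A$ contributes $-\frac12\ln(\lambda v_A)$, which proves the claim. \qed

\subsubsection{Proof of Proposition \ref{prop:sum}}

For $k\in\R^2\setminus\{0\}$, let $\fe(k):=E_*\big(|k|/\sqrt{1+k^2}\big)$, so that $\kappa^2=(1+k^2)^{-1}$. We have to expand $\sum_{k\ne0}\fe(k/\lambda)$.

\medskip
\noindent\textbf{Step 1: From the sum to the integral.} Near $\kappa'=0$, the functions $K'$ and $K+\frac2\pi K'\ln\kappa'$ are analytic in $\kappa'^2$. By \eqref{eq:Estar}, for small $k$,
\[
\fe(k)=-\alpha_1(k^2)\ln|k|+\alpha_2(k^2)
\]
with analytic $\alpha_1,\alpha_2$ and $\alpha_1(0)=\frac16$. In the same way, $\fe=\beta_1(\kappa^2)\ln\kappa+\beta_2(\kappa^2)$ for small $\kappa$, with analytic $\beta_1,\beta_2$. The series in \eqref{eq:Estar} shows that $\fe=O(\kappa^4|\ln\kappa|)$, so both $\beta_i(\kappa^2)$ are $O(\kappa^4)$. Hence $\fe$ and its derivatives are $O(|k|^{-4}\ln|k|)$ at infinity.

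Let $\fe_0(k):=\frac1{12}\int_1^\infty\e^{-sk^2}\,\frac{\mathrm ds}s$, which equals $-\frac16\ln|k|$ plus an entire function of $k^2$. Then $\fe-\fe_0$ is continuous and belongs to the Sobolev space $W^{3,1}(\R^2)$. Its Fourier transform is thus $O(|x|^{-3})$, and Poisson summation gives
\[
\sum_{k\in2\pi\Z^2\setminus\{0\}}(\fe-\fe_0)(k/\lambda)=\frac{\lambda^2}{4\pi^2}\int_{\R^2}(\fe-\fe_0)\dd k-(\fe-\fe_0)(0)+O(\lambda^{-1})\,.
\]
The function $\Theta(s)=\sum_{k\in2\pi\Z^2}\e^{-sk^2}$ equals $(4\pi s)^{-1}+O(\e^{-c/s})$ as $s\to0$. Therefore
\[
\sum_{k\ne0}\fe_0(k/\lambda)=\frac1{12}\int_{\lambda^{-2}}^\infty(\Theta(s)-1)\frac{\mathrm ds}s=\frac{\lambda^2}{48\pi}-\frac16\ln\lambda+\text{const}+o(1)\,.
\]
Since $\int\fe_0\dd k=\pi/12$, we arrive at
\begin{equation}\label{eq:Riemann}
\sum_{k\ne0}\fe(k/\lambda)=\frac{\lambda^2}{4\pi^2}\int_{\R^2}\fe\dd k-\frac16\ln\lambda+c_*+o(1)\,.
\end{equation}

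\noindent\textbf{Step 2: The integral.} In the variable $r=\kappa^2$, and with $b=\ln(4/\sqrt r)$,
\begin{equation}\label{eq:integral}
\frac1\pi\int_{\R^2}\fe\dd k=\int_0^1\Big(\frac{(2-r)KK'}{6\pi}-\frac{4b+\ln(1-r)}{24}\Big)\frac{\mathrm dr}{r^2}\,.
\end{equation}
Both pairs $(K,\mathsf E)$ and $(K',K'-\mathsf E')$ solve Legendre's system
\[
2r(1-r)\,\partial_rK=\mathsf E-(1-r)K\,,\qquad2r\,\partial_r\mathsf E=\mathsf E-K\,.
\]
It follows that
\[
\Xi(r):=\frac{\mathsf E\,(K'-\mathsf E')+(1-r)KK'}r\qquad\text{satisfies}\qquad\partial_r\Xi=-\frac{(2-r)KK'}{r^2}\,.
\]
We have $\Xi(r)\to0$ as $r\to1$. As $r\to0$, up to errors $O(r^2b)$,
\[
K=\tfrac\pi2\big(1+\tfrac r4\big)\,,\quad\mathsf E=\tfrac\pi2\big(1-\tfrac r4\big)\,,\quad K'=b+\tfrac r4(b-1)\,,\quad K'-\mathsf E'=b-1-\tfrac r4b\,.
\]
Over $(r,1)$, the first term in \eqref{eq:integral} thus integrates to
\[
\frac{\Xi(r)}{6\pi}=\frac1{24}\Big(\frac{4b-2}r-2b\Big)+o(1)\,.
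\]
The function $(4b+\ln(1-r))/r^2$ has the primitive $(2-4b)/r-(1-r)\ln(1-r)/r-\ln r$. Its integral over $(r,1)$ is
\[
\frac{4b-2}r-2b+1-4\ln2+o(1)\,.
\]
The divergent terms cancel, and \eqref{eq:integral} equals $(4\ln2-1)/24$. Inserting this into \eqref{eq:Riemann} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:general}}

By Proposition~\ref{prop:local} and Lemma~\ref{lem:QF}(b), $\varrho_N$ converges in $L^1(\R)$ to the Gaussian density $f$ with variance $\frac12\lr{u,W_\lambda^{-1}u}=Nv_A\delta^2$. Since $\varrho_N\le C$, the integrals of $\varrho_N\ln\varrho_N$ over bounded intervals converge. The tails are uniformly small, because
\[
\int_{|x|>R}|\varrho_N\ln\varrho_N|\dd x\le C\int_{|x|>R}\sqrt{\varrho_N}\dd x\le CR^{-1/2}\Big(\int x^2\varrho_N\dd x\Big)^{1/2}\,.
\]
Hence $-\int\varrho_N\ln\varrho_N\dd x$ converges to the entropy of $f$, which is $\frac12\ln(2\pi\e Nv_A\delta^2)$. Part (a) follows from \eqref{eq:split} and Proposition~\ref{prop:entropy}.

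By \eqref{eq:conditional}, the function $x\mapsto\chi(x)$ is continuous with Gaussian decay. Proposition~\ref{prop:local} therefore implies
\[
\sum_{n=0}^N\delta\,\big\|F_N(x_n)-f(x_n)^{1/2}\e^{\ii x_n\spp(w)}\chi_{W'}\big\|^2\to0\,,
\]
where $W'$ is the compression of $W_\lambda$ to $\fh_A\oplus\fh_B$. The number $\delta f(x_n)$ is the Gaussian weight in \eqref{eq:tower}. Let $\omega$ be the reduced state of $\chi_{W'}$ on $\cF(\fh_A)$, and put $\mathcal U_{N,n}=\e^{-\ii x_n\spp(w_A)}U_{n,\varphi_A}$. For $F,F'\in\cG$, the partial traces of $|F\rangle\langle F|$ and $|F'\rangle\langle F'|$ differ by at most $\norm{F-F'}(\norm F+\norm{F'})$ in trace norm. The Cauchy--Schwarz inequality now gives \eqref{eq:tower}, and Lemma~\ref{lem:QF}(a) gives the form of $\omega$. \qed

\subsection{Proof of Theorem \ref{thm:MG}}

By Theorem~\ref{thm:general}(a) and \eqref{eq:modes},
\begin{multline}\label{eq:final}
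\lim_{N\to\infty}\Big(S_N(A_\ell)-\frac12\ln\frac{2N}\lambda\Big)\\
=\frac12\ln(\pi\e)+\Big[\frac12\ln(\lambda v_A)+E_0(\lambda)\Big]+\sum_{k\ne0}E\big(|k|,\sqrt{k^2+\lambda^2}\big)\,.
\end{multline}
The right side depends only on $\ell$ and $\lambda$. Let $\lambda\to\infty$. By Proposition~\ref{prop:zero}, Proposition~\ref{prop:massive} with $m=1$, and Lemma~\ref{lem:elliptic}, the square bracket equals
\[
\tfrac13\ln\tfrac\lambda2+\Delta_\ell(1)+\gamma_0(\ell)+o(1)\,.
\]
By Propositions~\ref{prop:massive} and \ref{prop:sum} and dominated convergence, the sum in \eqref{eq:final} equals
\[
\frac{4\ln2-1}{48\pi}\,\lambda^2-\frac13\ln\lambda+2c_*+\sum_{k\ne0}\Delta_\ell(|k|)+o(1)\,.
\]
The two terms $\pm\frac13\ln\lambda$ cancel, and we obtain \eqref{eq:main} with
\begin{equation}\label{eq:gamma}
\gamma(\ell)=\frac12\ln(\pi\e)-\frac13\ln2+2c_*+\gamma_0(\ell)+\Delta_\ell(1)+\sum_{k\in2\pi\Z^2\setminus\{0\}}\Delta_\ell(|k|)\,.
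\end{equation}
\qed

\end{document}
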